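\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\numberwithin{prop}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\CH}{\mathbb{CH}^n}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Control on complex hyperbolic manifolds]{Control for Schr\"odinger equation on complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

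\begin{abstract}
We prove that the Schr\"odinger equation on a compact complex hyperbolic manifold of any dimension is observable and controllable from every nonempty open set. The underlying estimate shows that all semiclassical measures have full support, as conjectured by Athreya, Dyatlov and Miller \cite{adm}. The main step is to rule out concentration near totally geodesic complex submanifolds.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected complex hyperbolic manifold of complex dimension $n\geq2$, with Laplacian $\Delta$. For hyperbolic surfaces, which correspond to $n=1$, Jin \cite{jin} derived control of the Schr\"odinger equation from a semiclassical estimate of Dyatlov--Jin \cite{dj}. Our main result is that this estimate holds in every complex dimension.

\begin{thm}\label{t:semi}
Let $q\in C_0^\infty(T^*M)$ with $q|_{S^*M}\not\equiv0$. There are $C,h_0>0$ such that for $0<h<h_0$ and $u\in H^2(M)$,
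\begin{equation}\label{e:semi}
\|u\|_{L^2}\leq C\|\Op_h(q)u\|_{L^2}+C\frac{\log(1/h)}h\|(-h^2\Delta-1)u\|_{L^2}.
\end{equation}
\end{thm}

Applied to eigenfunctions, \eqref{e:semi} gives $\int|q|^2d\mu\geq C^{-2}$ for every semiclassical measure $\mu$. Hence $\supp\mu=S^*M$, which is the conjecture of Athreya--Dyatlov--Miller \cite{adm}. For the Schr\"odinger equation we obtain observability and control.

\begin{thm}\label{t:observe}
For each nonempty open $\Omega\subset M$ and $T>0$ there is $C$ such that
$$\|u_0\|_{L^2(M)}^2\leq C\int_0^T\|e^{it\Delta}u_0\|^2_{L^2(\Omega)}\,dt,\qquad u_0\in L^2(M).$$
\end{thm}

\begin{thm}\label{t:control}
For such $\Omega$, $T$ and each $u_0\in L^2(M)$ there is $f\in L^2((0,T)\times\Omega)$ for which the solution of $(i\partial_t+\Delta)u=f1_{(0,T)\times\Omega}$, $u(0)=u_0$, vanishes at time $T$.
\end{thm}

\begin{rem}
We do not assume that $M$ is arithmetic, and $M$ may contain infinitely many totally geodesic submanifolds. The constants are not effective, since the proof uses Ratner's theorems.
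\end{rem}

\subsection{Control for Schr\"odinger equations}

Lebeau \cite{lebeau} proved control under the geometric control condition, and Anantharaman--Rivi\`ere \cite{ar} replaced it in negative curvature by a bound on the entropy of the uncontrolled set. Control from an arbitrary open set holds on flat tori \cite{jaffard,haraux,komornik}, on hyperbolic surfaces \cite{jin}, and on surfaces with Anosov geodesic flow \cite{djn}. The last two results rest on the fractal uncertainty principle of Bourgain--Dyatlov \cite{bd}. Recent extensions on surfaces concern noncompact covers \cite{fgw} and rough potentials \cite{wzz}.

In higher dimensions, Athreya--Dyatlov--Miller \cite{adm} showed that the support of a semiclassical measure on a complex hyperbolic manifold contains $S^*\Sigma$ for some compact totally geodesic complex submanifold $\Sigma$. This gives full support if $M$ has no proper submanifolds of this kind. Kim--Miller \cite{km} proved the analogue for real hyperbolic manifolds, and Cunningham \cite{cun} applied the method of \cite{adm} to spectral gaps. The difficulty in general is that the uncontrolled set may contain $S^*\Sigma$, and then it is not porous along the leaves on which the uncertainty principle is applied.

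\subsection{Outline of the proof}

As in \cite{adm}, we work along the fast unstable and stable leaves, which are one-dimensional and have exponent $2$. Put $N=\log(1/h)$. The unstable leaf at time $t$ is then Fourier dual to the stable leaf at time $t-N/2$.

Suppose that a geodesic stays near $S^*\Sigma$ for a long time. In the first half of the stay it is confined to a short piece of its fast unstable leaf, and in the second half to a short piece of its fast stable leaf. The uncertainty principle therefore forces long stays to repeat with period $N/2$. This does not yet give a contradiction, since each constraint holds exactly half of the time. A similar balance is familiar for cusp excursions; compare the work of Cohen--Li--Tao \cite{clt} on escape of mass, which uses the nonlinear uncertainty principle of Cohen--Dyatlov \cite{cd}.

We break the balance differently. Using that the lattice is algebraic and cocompact, we show in Lemma \ref{l:exit} that every exit from a long stay carries a further constraint. This lemma is in the spirit of effective closing lemmas such as the one in \cite{emv}. It implies that long stays are rare (Proposition \ref{p:tail}). What remains of the uncontrolled set is still not porous, but it is covered by a nonuniform version of the argument of \cite{bd} (Lemma \ref{l:bd}).

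\subsection{Notations}

We follow \cite{semi} for semiclassical analysis and identify $S^*M$ with $SM$. The curvature is normalized to lie in $[-4,-1]$. Constants $C,c>0$ may change from line to line. The letter $\epsilon$ denotes an arbitrarily small number, on which constants may depend.

We often use the following fact, proved by expansion in Fourier series. Multiplying the kernel of an operator by $F(\xi,\eta)$, where $\xi$ and $\eta$ are bounded functions of the two variables and $F$ has bounded derivatives, multiplies its norm by at most a constant. We call $F$ a \emph{smooth factor}.

\section{Proof of the theorems}

Fix nonempty open sets $\cU\Subset\cU'\Subset SM\cap\{q\neq0\}$.

\subsection{Fast leaves and stays}

Let $\la\cdot,\cdot\ra$ be the standard Hermitian form of signature $(n,1)$, linear in the first variable. Points of $\CH$ are represented by vectors with $\la p,p\ra=-1$, and $\cosh d(p,p')=|\la p,p'\ra|$. Write $M=\Gamma\backslash\CH$ with $\Gamma\subset SU(n,1)$.

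A unit tangent vector is a pair $\rho=(x,y)$ of null vectors with $\la x,y\ra=-1$, up to a common phase. Its base point is $(x+y)/\sqrt2$, and $x,y$ represent its forward and backward endpoints. We use the same letter for its image in $SM$. The geodesic flow and the two fast flows are
$$\varphi_t\rho=(e^tx,e^{-t}y),\qquad u^+_s\rho=(x+isy,y),\qquad u^-_s\rho=(x,y+isx).$$
The full unstable manifold of $\rho$ consists of the points
\begin{equation}\label{e:heis}
\big(x+z+(\tfrac12|z|^2+is)y,\ y\big),\qquad z\perp x,y,\quad s\in\R,
\end{equation}
where $|z|^2=\la z,z\ra$. The flow $\varphi_t$ multiplies the slow coordinate $z$ by $e^t$ and the fast coordinate $s$ by $e^{2t}$. Exchanging $x$ and $y$ reverses time. We write $\|A\|_\rho$ for the operator norm of a matrix in a basis made of $x$, $y$ and an orthonormal basis of $\{x,y\}^\perp$.

\begin{lem}\label{l:holes}
There are proper compact immersed totally geodesic complex submanifolds $\Sigma_1,\dots,\Sigma_{m_0}$, possibly none, with the following property. For each $\delta>0$ there are $T_\delta,\nu>0$ such that if $\dist(\rho,\bigcup S\Sigma_i)\geq\delta$, then for either sign each of $[0,T_\delta]$ and $[-T_\delta,0]$ contains an interval of length $\nu$ on which
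$$\varphi_tu^\pm_s\rho\in\cU\quad\text{for some }|t|\leq T_\delta.$$
\end{lem}

\begin{proof}
By \cite[\S3]{adm}, the closure of $\{\varphi_tu_s^\pm\rho:t,s\in\R\}$ is $S\Sigma$ for a compact immersed totally geodesic complex submanifold $\Sigma$. By Ratner's equidistribution theorem \cite{ratner}, the closure does not change if $s$ is restricted to a half-line. By compactness it suffices to show that only finitely many $\Sigma$ are maximal among those with $S\Sigma\cap\cU=\emptyset$.

Suppose that there is an infinite sequence $\Sigma_i$. There are only countably many compact $\Sigma$, so each $\Sigma_i$ contains a complex geodesic lying in no smaller one. The closure $Z_i\subset\Gamma\backslash SU(n,1)$ of the corresponding $SU(1,1)$-orbit is homogeneous and projects onto $S\Sigma_i$. By Mozes--Shah \cite{ms}, a subsequence of the $Z_i$ equidistributes in a connected homogeneous set $Z$, and $Z_i\subset Zg_i$ with $g_i\to1$. The projection of $Z$ misses $\cU$ and is invariant under $\varphi_t$ and $u_s^\pm$. It is thus a countable union of sets $S\Sigma$, and by Baire's theorem and analyticity it is a single $S\Sigma$. A lift of the chosen complex geodesic is within bounded distance of a lift of $\Sigma$, hence lies in it. So $\Sigma_i\subset\Sigma$, contradicting maximality.
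\end{proof}

It suffices to prove \eqref{e:semi} on a finite cover. Stabilizers of totally geodesic subspaces are separable in $\Gamma$ \cite{bergeron}, so we may assume that each $\Sigma_i$ is embedded. Different $\Sigma_i$ may still intersect.

A lift of $\Sigma_i$ is given by a subspace $E\subset\mathbb C^{n+1}$ with $E^\perp$ positive definite. Let $\Pi$ be the set of orthogonal projections $\pi$ onto all these spaces $E^\perp$. If the lift is at distance $d$ from the base point of $\rho$, then $\|\pi\|_\rho\asymp e^{2d}$. In particular at most $Ce^{Cr}$ elements of $\Pi$ satisfy $\|\pi\|_\rho\leq e^r$.

Fix $\ve_0>0$ so small that the tubes $\{|\pi x|,|\pi y|\leq e^{100}\ve_0\}$ around distinct lifts of the same $\Sigma_i$ are disjoint. A \emph{stay} of the orbit of $(x,y)$ is a nonempty, possibly infinite, interval
$$[a,b]=\{t:\ e^t|\pi x|\leq\ve_0,\ e^{-t}|\pi y|\leq\ve_0\},\qquad\pi\in\Pi.$$
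Stays near the same $\Sigma_i$ are at least $200$ apart, so each time lies in at most $m_0$ stays. At a time lying in no stay of length $\geq L$, the orbit is at distance at least $ce^{-L}$ from $\bigcup S\Sigma_i$.

If $[0,\sigma]$ lies in the first half of a stay, then $|\pi x|\leq e^{-2\sigma}|\pi y|$. This confines the point within its fast leaf, because for $\pi y\neq0$
\begin{equation}\label{e:thin}
\{s:\ |\pi(x+isy)|\leq\delta|\pi y|\}\quad\text{has diameter at most }2\delta.
\end{equation}

For $X\subset\R$, let $\#_\sigma X$ be the least number of intervals of length $e^{-2\sigma}$ covering $X$.

\begin{lem}\label{l:count}
There are $c,C>0$ with the following property. Let $\rho\in SM$, $\sigma\geq1$, and let $\mathcal V$ be a union of at most $c\sigma$ unit intervals. Put
$$X=\{s\in[-1,1]:\ \varphi_tu_s^+\rho\notin\cU\text{ for all }t\in[0,\sigma]\setminus\mathcal V\}.$$
Let $X'\subset X$ consist of those $s$ for which a stay of $u_s^+\rho$ contains $[0,3\sigma/4]$. Then $\#_\sigma(X\setminus X')\leq Ce^{(2-c)\sigma}$. The same bound holds for $X'$ unless $0$ lies in a stay of $\rho$ of length $\geq\sigma/2$.
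\end{lem}

\begin{proof}
We may assume that $\sigma$ is large. For $s\in X'$ we have $|\pi(x+isy)|\leq e^{-3\sigma/4}$ for one of boundedly many $\pi$. If $|\pi y|\geq e^{-\sigma/2}$, we apply \eqref{e:thin}. Otherwise $|\pi x|,|\pi y|\leq2e^{-\sigma/2}$, and $\rho$ has a long stay.

For $X\setminus X'$, fix a large $K$ with $e^{2K}$ an integer, and call a stay long if its length is at least $100K$.

First consider those $s$ for which long stays cover half of $[3\sigma/4,\sigma]$. These stays begin after time $0$, so their first halves cover a part of $[0,\sigma]$ of measure at least $\sigma/(16m_0)$. They contain at least $\sigma/(32m_0K)$ of the intervals $[jK,(j+1)K]$. Fix the set of these $j$. By \eqref{e:thin}, for each of them an interval of length $e^{-2jK}$ has at most $C$ relevant subintervals of length $e^{-2(j+1)K}$. The covering number is therefore at most
$$C_K2^{\sigma/K}e^{2\sigma}(Ce^{-2K})^{\sigma/(32m_0K)},$$
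which suffices if $K$ is large.

The remaining orbits spend time at least $\sigma/8$ at distance $\geq\delta=\delta(K)$ from $\bigcup S\Sigma_i$. Call a dyadic interval of length $2T_\delta e^{-2t}$ exposed if one of its points has this property at time $t$ and $[t-T_\delta,t+T_\delta]\subset[0,\sigma]\setminus\mathcal V$. By Lemma \ref{l:holes} there is $K'$ such that an exposed interval has a descendant, $K'$ generations later, which misses $X$. If $c$ is small, each remaining $s$ lies in at least $c'\sigma$ exposed intervals whose generations belong to one class modulo $K'$. For each class, distribute unit mass down the tree in steps of $K'$ generations, equally among the descendants which meet $X$. This bounds the covering number by $Ce^{2\sigma}(1-2^{-K'})^{c'\sigma}$.
\end{proof}

\subsection{Exits from long stays}

For a matrix $A$ which is self-adjoint for the form, put $\beta_\rho(A)=\Re\la Ax,y\ra$. If $e$ runs over an orthonormal basis of $\{x,y\}^\perp$, then
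\begin{equation}\label{e:trace}
\sum_e\la Ae,e\ra=\tr A+2\beta_\rho(A).
\end{equation}
Thus $\beta_\rho$ depends only on the span of $x,y$ and is invariant under $\varphi_t$ and $u_s^\pm$. A stay of length $\geq L$ gives $|\beta_\rho(\pi)|\leq\ve_0^2e^{-L}$.

By local rigidity we may assume that $\Gamma$ has entries in a number field \cite[Chapters VI--VII]{rag}. Each $E$ is spanned by attracting eigenvectors of elements of $\Gamma$, so the elements of $\Pi$ also have entries in one number field. If $\rho$ lies in a fixed fundamental domain, $r\geq1$ and $\|\pi\|_\rho\leq e^r$, then $\pi$ is conjugate to one of $m_0$ fixed projections by a word of length at most $Cr$. Its height is therefore at most $e^{Cr}$. By Liouville's inequality, a nonzero minor formed from the real and imaginary parts of entries of such projections has modulus at least $e^{-Cr}$. Cramer's rule gives
\begin{equation}\label{e:liouville}
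|\beta_\rho(A)|\leq e^{Cr}\delta\|A\|_\rho\quad\text{for }A\in\operatorname{span}_\R\{\pi\in\Pi:\|\pi\|_\rho\leq e^r,\ |\beta_\rho(\pi)|\leq\delta\}.
\end{equation}
By $\Gamma$-invariance this holds for all $\rho$.

Let $P$ be a large constant, let $L$ be a large integer, and put $d_0=(n+1)^2$. Suppose that $\rho=(x,y)$ is the exit point of a stay of length $\geq L$. That is, $|\pi_0x|=\ve_0$ and $|\pi_0y|\leq\ve_0e^{-L}$ for some $\pi_0\in\Pi$. For $0\leq j\leq d_0$ put $r_j=P^{j-d_0-1}L$ and
$$\Pi_j(\rho)=\{\pi\in\Pi:\ \|\pi\|_\rho\leq e^{r_j},\ |\beta_\rho(\pi)|\leq2^je^{-L}\},\qquad W_j(\rho)=\operatorname{span}_\R\Pi_j(\rho).$$
These spaces are nonzero and increasing, so there is a least $j<d_0$ with $W_j=W_{j+1}$. Write $r=r_j$, and note that $Pr\leq L/P$.

We call the exit \emph{isolated} if $|\pi y|\leq1$ for all $\pi\in\Pi_j(\rho)$, and \emph{crowded} otherwise. Its \emph{type} consists of this alternative and the numbers $L$, $j$, $\dim W_j$.

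\begin{lem}\label{l:exit}
Let $P$ be large enough and $L$ large depending on $P$. Let $\mathcal Z$ be the $e^{-2L}$-neighborhood of the set of points $\varphi_t\rho'$, where $|t|\leq20$ and $\rho'$ is an exit point of a given type. Let $\rho\in SM$.
\begin{enumerate}
\item[(a)] For an isolated type and $0\leq\tau\leq r/5$, the set $\{s\in[-1,1]:\varphi_{-\tau}u^-_s\rho\in\mathcal Z\}$ has diameter at most $Ce^{-2\tau}$.
\item[(b)] For a crowded type, the set $\{|s|\leq e^{Pr/10}:u^+_s\rho\in\mathcal Z\}$ is covered by $e^{Pr/40}$ unit intervals.
\end{enumerate}
\end{lem}

\begin{proof}
The constants $C$ in this proof do not depend on $P$.

(a) Let $s,s'$ lie in the set. Let $\rho'$ be the exit point belonging to $s$, and $\pi$ the projection of the stay belonging to $s'$. The two exit points are at distance at most $2\tau+C$, so $\|\pi\|_{\rho'}\leq Ce^{4\tau}\leq e^r$. By the invariance of $\beta$ we get $\pi\in\Pi_j(\rho')$. Since $\rho'$ is isolated, $|\pi(y+isx)|\leq Ce^{-\tau}$. The exit belonging to $s'$ gives $|\pi(y+is'x)|\leq Ce^{-\tau}$ and $|\pi x|\geq ce^\tau$. Subtracting proves (a).

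(b) Let $\mathcal E$ be a maximal $1$-separated subset of the set. If $\rho',\rho''$ are exit points belonging to two of its elements, then $\|\cdot\|_{\rho'}\leq Ce^{Pr/5}\|\cdot\|_{\rho''}$. Hence $\Pi_j(\rho'')\subset\Pi_{j+1}(\rho')$ and $W_j(\rho'')\subset W_j(\rho')$. The dimensions agree, so all these exits have the same space $W=W_j$.

Let $\pi_0$ be the projection of one of the stays. Then $|\pi_0y|\leq Ce^{-L}$, and $|\pi_0(x+isy)|\asymp1$ on the whole segment. For $s\in\mathcal E$ choose $\gamma_s\in\Gamma$ with $\gamma_s^{-1}u_s^+\rho$ in a fixed compact set. The pair $(\gamma_s^{-1}\pi_0\gamma_s,\gamma_s^{-1}W\gamma_s)$ takes at most $e^{Cr}$ values. We show that each value is taken at most $Pre^{Cr}$ times, which proves (b) for large $P$.

Fix a value and move $\rho$ along the leaf so that it is taken at $s=0$. If it is also taken at $s\neq0$, then $\gamma=\gamma_s\gamma_0^{-1}$ preserves $\pi_0$ and $W$. Moreover
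$$\gamma=U_sg,\qquad U_sv=v-is\la v,y\ra y,\qquad\|g^{\pm1}\|_\rho\leq C,$$
because the isometry $U_s$ maps $\rho$ to $u^+_s\rho$. Write $\gamma y=\alpha x+\alpha'y+z$ with $z\perp x,y$.

Since the exit at $s$ is crowded, there is $\pi\in W\cap\Pi$ such that $\pi'=U_s^{-1}\pi U_s$ satisfies $\|\pi'\|_\rho\leq Ce^r$ and $|\pi'y|\geq c$. Now $\gamma\pi\gamma^{-1}$ lies in $W$ and has norm at most $e^{CPr}$. So \eqref{e:liouville} gives $|\beta_\rho(\gamma\pi\gamma^{-1})|\leq1$. By \eqref{e:trace}, $|\pi e|\leq C$ for every unit vector $e$ in $\gamma^{-1}\{x,y\}^\perp=g^{-1}\{x,y\}^\perp$. These vectors are bounded in the basis of $\rho$, and
$$|\pi e|=|\pi'e+is\la e,y\ra\pi'y|.$$
It follows that $|s\la e,y\ra|\leq Ce^r$, that is, $|s||z|\leq Ce^r$. Since $|\pi_0\gamma y|=|\pi_0y|\leq Ce^{-L}$ and $|\alpha'|\leq C|s|$, we also get $|\alpha|\leq C|z|+C|s|e^{-L}$. Hence $|s\alpha|\leq Ce^r$.

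Let $t$ be an integer with $e^{2t}\asymp|s|$, and let $p$ be the base point of $\varphi_{-t}\rho$. From $\gamma=U_sg$ we have
$$|\la\gamma y,y\ra|=|\alpha|,\quad|\la\gamma y,x\ra|\leq C+|s\alpha|,\quad|\la\gamma x,y\ra|\leq C,\quad|\la\gamma x,x\ra|\leq C|s|.$$
Thus $\cosh d(\gamma p,p)\leq Ce^r$. As $\Gamma$ is cocompact, there are at most $e^{Cr}$ such $\gamma$ for each of the at most $Pr$ values of $t$. Finally, $\gamma$ determines $s$ up to a bounded error.
\end{proof}

We fix $P$ from now on.

\subsection{Uncertainty on the line}

For $X,Y\subset[-1,1]$ and $\Lambda=e^{2\sigma}\geq1$, let $\cN_\sigma(X,Y)$ be the supremum of the norms of the matrices $\Lambda^{-1/2}(e^{i\vartheta\Lambda xy})$. Here $\vartheta\in[\frac12,2]$, and $x,y$ run over $\Lambda^{-1}$-separated subsets of $X,Y$. By inserting smooth factors, $\cN_\sigma$ is comparable to the norm of the unitary Fourier transform with this phase between the $C/\Lambda$-neighborhoods of $X$ and $Y$. Unitarity and the Hilbert--Schmidt bound give
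\begin{equation}\label{e:volume}
\cN_\sigma(X,Y)\leq C\min\big(1,\ e^{-\sigma}(\#_\sigma X\cdot\#_\sigma Y)^{1/2}\big).
\end{equation}
We also have
\begin{equation}\label{e:submult}
\cN_{\sigma_1+\sigma_2}(X,Y)\leq C\sup_{Y'}\cN_{\sigma_1}(X,Y')\,\sup_{X'}\cN_{\sigma_2}(X',Y),
\end{equation}
where $X'=e^{2\sigma_1}(X-x_0)\cap[-1,1]$ and $Y'=e^{2\sigma_2}(Y-y_0)\cap[-1,1]$ for arbitrary $x_0,y_0$. This is the factorization of the fast Fourier transform. To prove it, assign to $x$ the nearest point $x_0$ of a maximal $e^{-2\sigma_1}$-separated subset of $X$, and to $y$ the nearest point $y_0$ of a maximal $e^{-2\sigma_2}$-separated subset of $Y$. In
$$xy=xy_0-x_0y_0+x_0y+(x-x_0)(y-y_0)$$
the last term gives a smooth factor. The other three give a product of three matrices through the space $\ell^2(\{(x_0,y_0)\})$. The first is block diagonal in $x_0$, the second is diagonal and unitary, and the third is block diagonal in $y_0$.

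The next lemma adapts the proof of \cite{bd} to sets which are only sparse at most scales around each point. Let $X,Y\subset\R$ be finite unions of intervals. We say that $x\in X$ is \emph{$\nu$-good at scale $k$} if $\R\setminus X$ contains an interval of length $\nu e^{-2k}$ within distance $\nu^{-1}e^{-2k}$ of $x$. We say that $\eta\in Y$ is \emph{$B$-good at scale $k$} if $\sum_{j\geq1}n_j/j^2\leq B$. Here $n_j$ is the least number of intervals of length $e^{2(k+j)}/j$ covering $\{\xi\in Y:|\xi-\eta|\leq e^{2(k+j)}\}$.

\begin{lem}\label{l:bd}
For all $\delta,\nu,B>0$ there is $K_0$ with the following property. Let $K\geq K_0$, and suppose that each point of $X$ and of $Y$ is good at all but $\delta^2K$ of the scales $1,\dots,K$. Then $\|f\|_{L^2(X)}\leq C\delta\|f\|_{L^2}$ whenever $\supp\hat f\subset Y$, where $C$ is an absolute constant.
\end{lem}

\begin{proof}
\emph{Step 1: one scale.} We work at scale $0$. Let $X_0,Y_0$ be the sets of good points, and let $H$ be the union of the middle halves of all intervals of length $\nu$ in $\R\setminus X$. We claim that if $\supp\hat g\subset Y+[-1,1]$ and $\supp\hat g_0\subset Y_0+[-1,1]$, then
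\begin{equation}\label{e:uc}
\|g\|_{L^2(X_0)}\leq2\|g-g_0\|+\delta\|g\|+C_{\delta,\nu,B}\|g\|_{L^2(H)}.
\end{equation}
In this step constants may depend on $\nu$ and $B$.

Let $\eta$ run over a maximal $1$-separated subset of $Y_0$. Put
$$\theta(\xi)=\frac{|\xi|}{\log(3+|\xi|)},\qquad\omega_\eta(\xi)=\la\xi\ra^{1/2}+\big(\theta(\xi)-\dist(\xi,Y-\eta)\big)_+.$$
These weights are uniformly Lipschitz, and goodness gives $\int\omega_\eta\la\xi\ra^{-2}d\xi\leq C$. For such weights the quantitative Beurling--Malliavin theorem \cite[Lemma 2.11]{bd} provides $\psi_\eta$ with
$$\supp\psi_\eta\subset[-\nu/8,\nu/8],\qquad|\hat\psi_\eta|\leq Ce^{-c\omega_\eta},\qquad\|\hat\psi_\eta\|_{L^2(-1,1)}\geq c.$$
For $v\in L^2$ let $Gv(x)$ be the family $(\psi_\eta*(e^{-i(\eta+\tau)\cdot}v))(x)$, with the $L^2$ norm in $\eta$ and $\tau\in[-4,4]$. By Plancherel, $\|Gv\|_{H^1}\leq C\|v\|$. Together with the properties of $\psi_\eta$ this gives
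\begin{equation}\label{e:frame}
|Gv(x)|\leq C\|v\|_{L^2(x-\nu/8,x+\nu/8)},\qquad\|1_{Y_0+[-2,2]}(D)v\|\leq C\|Gv\|.
\end{equation}

The spectral assumption on $g$ gives $\|e^{c\theta(D)}Gg\|\leq C\|g\|$. Hence $\sum_p\|\partial^pGg\|^2/M_p^2\leq C\|g\|^2$ for $M_p=(Cp\log(p+2))^p$, which defines a quasi-analytic class. By the Denjoy--Carleman theorem and compactness, for any $\delta'>0$, any interval $I$ of fixed length and any subinterval $I'$ of length $\nu/4$,
$$\|F\|_{L^2(I)}^2\leq\delta'\sum_pM_p^{-2}\|\partial^pF\|^2_{L^2(I)}+C_{\delta',|I|}\|F\|^2_{L^2(I')}.$$
Apply this to the components of $Gg$ and sum over a cover with bounded overlap. Using \eqref{e:frame}, we get for every $R$
$$\|Gg\|_{L^2(X_0+[-R^3,R^3])}\leq R^{-1}\|g\|+C_R\|g\|_{L^2(H)}.$$

Let $\chi$ be the convolution of $1_{X_0+[-R^2,R^2]}$ with the Fej\'er kernel of bandwidth $1/R$. For large $R$ we have $\chi\geq\frac12$ on $X_0$, $\chi\leq C/R$ outside $X_0+[-R^3,R^3]$, and $|\chi'|\leq C/R$. The first bound in \eqref{e:frame} gives $\|G(\chi g)-\chi Gg\|\leq C\|g\|/R$. The second gives $\|\chi g\|\leq\|g-g_0\|+C\|G(\chi g)\|$. Taking $R$ large proves \eqref{e:uc}.

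\emph{Step 2: iteration.} Let $\|f\|=1$. For at least half of the scales, both the part of $f$ on the bad points of $X$ and the part of $f$ with bad frequencies have norm at most $2\delta$. Take $J$ large, then $R$ large, and choose such scales $k_1<\dots<k_J$ with $e^{2k_{j+1}}\geq10Re^{2k_j}$. This is possible for large $K$.

Let $H_j$ be the set $H$ at scale $k_j$. Convolving with a Fej\'er kernel, we find $0\leq\chi_j\leq1$ of bandwidth $Re^{2k_j}$ with $\chi_j\leq\frac12$ on $H_j$ and $\chi_j\geq2^{-1/J}$ on $X$. Put $f_j=\chi_j\cdots\chi_1f$. Then
$$\tfrac34\|f_{j-1}\|^2_{L^2(H_j)}\leq\|f_{j-1}\|^2-\|f_j\|^2,$$
so $\|f_{j-1}\|_{L^2(H_j)}\leq2J^{-1/2}$ for some $j$. Apply \eqref{e:uc} at scale $k_j$ to $g=f_{j-1}$, taking for $g_0$ the product of $\chi_{j-1}\cdots\chi_1$ and the part of $f$ with good frequencies. For large $J$ this gives $\|f_{j-1}\|_{L^2(X)}\leq8\delta$. Since $|f|\leq2|f_{j-1}|$ on $X$, the lemma follows.
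\end{proof}

\subsection{Words and reduction to the boundary}

Put $N=\log(1/h)$, $w=N/10^4$ and $t_k=kw$. We work on the time interval $[0,T_0N]$, where the integer $T_0$ will be fixed later. The intervals $[t_k,t_{k+1}]$ are called \emph{blocks}. Their number does not depend on $h$.

Choose a maximal $h^{1/36}$-separated set of \emph{centers} $\omega\in SM$. Take symbols $\theta_\omega\geq0$, bounded in $S_{1/36}$ and supported within $2h^{1/36}$ of $\omega$, whose sum is $1$ within $ch^{1/36}$ of $S^*M$. A \emph{word} $\cW$ assigns to each block a set $\mathcal A_k$ of centers. With $U(t)=e^{ith\Delta/2}$ put
$$A_\cW=\Theta_{\rm last}U(w)\cdots\Theta_1U(w)\Theta_0,\qquad\Theta_k=\sum_{\omega\in\mathcal A_k}\Op_h(\theta_\omega).$$
The operators $\Theta_k$ are uniformly bounded. Partitioning the sets $\mathcal A_k$ writes $A_\cW$ as a sum of operators of the same form. If there are $J$ terms, one has norm at least $\|A_\cW\|/J$. We call the passage to this term \emph{refining at cost $J$}.

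An orbit \emph{follows} $\cW$ on the $k$th block if at time $t_k$ it is within $h^{1/40}$ of $\mathcal A_k$.

Identify $\partial\CH$ with the sphere $\mathbb S$ of null vectors with last coordinate $1$. Let $B_\lambda$ have the kernel
$$\lambda^{n-1/2}|\la x,y\ra|^{-n}e^{i\lambda\Phi(x,y)},\qquad\Phi(x,y)=\log|\la x,y\ra|.$$
We only use it between small disjoint open sets. If $x,y$ have coordinates $(z,s)$, $(z',s')$ as in \eqref{e:heis} around $(x_0,y_0)$, then up to functions of one variable
\begin{equation}\label{e:phase}
\Phi=\log\big|1-\la z,z'\ra+(\tfrac12|z|^2+is)(\tfrac12|z'|^2-is')\big|.
\end{equation}
This equals $ss'-\Re\la z,z'\ra$ up to terms of order at least two in each of $x-x_0$ and $y-y_0$. In particular $\Phi$ is nondegenerate.

\begin{lem}\label{l:cut}
Fix a cover of $SM$ by finitely many small open sets $O$, lifted to $S\CH$, and a time $t_k$, called the \emph{cut}. Then
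$$\|A_\cW\|\leq C\sup_O\sup_{1/2\leq h\lambda\leq2}\|1_XB_\lambda1_Y\|+O(h^\infty).$$
Here $X$ is the $h^{34/35}$-neighborhood of the forward endpoints of orbits which lie in $O$ at time $t_k$ and follow $\cW$ on all later blocks. The set $Y$ is defined in the same way by backward endpoints and earlier blocks. If no orbit follows $\cW$ on all blocks, then $A_\cW=O(h^\infty)$.
\end{lem}

\begin{proof}
The plane waves $e^\pm_{\lambda,x}(p)=|\la p,x\ra|^{-n\mp i\lambda}$ are eigenfunctions which move towards and away from $x$ respectively. They define two unitary Helgason transforms $\mathcal F_\pm:L^2(\CH)\to L^2(\R_+\times\mathbb S)$. The operator $\mathcal F_+\mathcal F_-^*$ acts for each $\lambda$ by the normalized intertwining operator. Off the diagonal and for $\lambda\geq1$, its kernel is a bounded multiple of that of $B_\lambda$; see \cite{helgason}.

Write $A_\cW=A_+A_-$ with $A_-=U(w)\Theta_{k-1}\cdots\Theta_0$. Insert a microlocal partition of unity $\sum\chi'\chi$, with $\chi,\chi'$ microlocalized in the cone over $O$ and identified with their lifts. We claim that
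\begin{equation}\label{e:wkb}
\chi A_-=\mathcal F_-^*1_{[1/(2h),2/h]\times Y}\mathcal F_-\chi A_-+O(h^\infty).
\end{equation}

This follows from Anantharaman's propagation of plane waves \cite{ana}. Expand the initial data in cut-off waves $a\,e^-_{\lambda,y}$. Each $\Theta_j$ preserves this form modulo $O(h^\infty)$. It restricts the amplitude to the points where the ray from $y$, with speed $h\lambda$, lies in the support of its symbol. In particular $h\lambda=1+O(h^{1/36})$. The propagator $U(w)$ also preserves this form on $\CH$ and transports the support along the rays. Indeed, the transport equations are solved by composing with the motion towards $y$, whose derivatives are bounded uniformly in time. So the amplitudes remain in $S_{1/36}$, and each further term of the WKB expansion gains a factor $Nh^{1-2/36}$.

Pushing down to $M$ and applying $\chi$, we obtain at most $h^{-C}$ waves $a\,e^-_{\lambda,y'}$. Each $y'$ is the backward endpoint of an orbit through $O$ which follows the earlier blocks. By integration by parts, the transform $\mathcal F_-$ of such a wave at $(\lambda'',y'')$ is negligible unless $|\lambda-\lambda''|+h^{-1}|y'-y''|\leq h^{-1/35}$. This proves \eqref{e:wkb}, and also the last assertion.

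The same argument applies to $A_+^*$ with time reversed. Combining the two identities proves the lemma.
\end{proof}

We also need a standard localization. Suppose that $Y$ is a union of balls of radius $r_Y\geq h$, and let $\psi$ be a smooth cutoff to $Y$ at this scale. The kernel of $B_\lambda\psi^2B_\lambda^*$ is $O(h^\infty)$ for $|x-x'|\geq h^{1-\epsilon}/r_Y$. Hence, at the cost of a factor $h^{-C\epsilon}$ and of doubling the balls,
\begin{equation}\label{e:localize}
\text{$X$ may be replaced by its intersection with a ball of radius $h/r_Y$.}
\end{equation}
The same holds with $X$ and $Y$ exchanged. From now on we omit $O(h^\infty)$ remainders.

\subsection{Uncertainty along fast leaves}

Let $Q=[t,t+\sigma]$ with $1\leq\sigma\leq w$. We call $Q^-=Q-N/2$ its \emph{partner}.

An orbit is \emph{admissible on $Q$} if throughout $Q$ it is within $h^{1/45}$ of a time shift, by at most $10$, of an orbit which follows $\cW$ on all blocks within $N/45$ of $Q$. A \emph{forward leaf set} of $Q$ is the set of $s\in[-1,1]$ for which the orbit passing through $u_s^+\rho$ at time $t$ is admissible on $Q$, where $\rho$ is arbitrary. \emph{Backward leaf sets} are defined using $u_s^-\rho$ at time $t+\sigma$.

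\begin{lem}\label{l:leaf}
We have $\|A_\cW\|\leq Ch^{-\epsilon}\sup\cN_\sigma(X_1,Y_1)$, where $X_1$ runs over the forward leaf sets of $Q$ and $Y_1$ over the backward leaf sets of $Q^-$.
\end{lem}

\begin{proof}
Put the cut $t_*$ within $w$ of $t-N/4$. Enlarge $X$ and $Y$ to their neighborhoods of radii
$$r_X=e^{-2(t+\sigma-t_*)},\qquad r_Y=e^{-2(t_*-t+N/2)}.$$
By \eqref{e:localize} we may restrict to balls around $x_0,y_0$ whose radii are small multiples of $h/r_Y=e^{2\sigma}r_X$ and $h/r_X=e^{2\sigma}r_Y$. These radii are at most $h^{0.49}$. By \eqref{e:phase}, up to a smooth factor $B_\lambda$ is now the product of the Fourier transforms in $z$ and in $s$. The transform in $z$ is unitary, so it suffices to bound the transform in $s$ between the projections of the two sets.

Consider an orbit through $O$ whose forward endpoint has coordinates $(z,s)$. During $Q$ it is within $h^{1/5}$ of a small time shift of the orbit of $u_s^+(x_0,y_0)$. Indeed, $z$ has grown by at most $e^{N/4+2w}$, and the stable coordinates have contracted. After rescaling, the projection of $X$ thus lies within $Ce^{-2\sigma}$ of a forward leaf set. The same applies to $Y$.
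\end{proof}

The rescaled pieces of a leaf set of $Q$ are contained in leaf sets of subintervals of $Q$. By \eqref{e:submult}, if $Q$ is divided into $p$ intervals, the supremum in Lemma \ref{l:leaf} is at most $C^p$ times the product of the suprema for these intervals.

We say that $\cW$ \emph{forces} the stay $[a,b]$ near $\Sigma_i$ if the following holds. Any orbit which follows $\cW$ on a union of consecutive blocks has a stay near $\Sigma_i$ which agrees with $[a,b]$ on this union, up to moving the endpoints by at most $5$. Since $\Sigma_i$ is embedded, it is enough to check this on overlapping neighborhoods of the single blocks.

\begin{lem}\label{l:verylong}
If $\cW$ forces a stay throughout a time interval of length $1.05N$, then $\|A_\cW\|\leq Ch^{1/100}$.
\end{lem}

\begin{proof}
Cut near the middle of the interval. Then $|\pi x|\leq h^{0.52}$ on $X$ and $|\pi y|\leq h^{0.52}$ on $Y$ for a single $\pi$. Localize to balls of radius $h^{0.48}$ centered in $\ker\pi$. As above, $B_\lambda$ becomes a Fourier transform. The variables $\pi z$ and $\pi z'$ are dual to each other and both are $O(h^{0.52})$, so the Hilbert--Schmidt bound in these variables applies.
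\end{proof}

For a stay $[a,b]$ of length at most $1.05N$ put $A=\min((b-a)/2,\,0.45N)$. We call $[a,a+A]$ its \emph{initial segment} and $[b-A,b]$ its \emph{terminal segment}.

Let $Q=[t,t+\sigma]$ lie in the initial segment of a forced stay. If $t-a\leq N/50$, then admissible orbits satisfy $|\pi y|\geq ch^{1/50}$ and $|\pi x|\leq Ce^{-2\sigma}|\pi y|$ at time $t$. By \eqref{e:thin},
\begin{equation}\label{e:shallow}
\#_\sigma X_1\leq C\quad\text{for every forward leaf set $X_1$ of $Q$.}
\end{equation}
Deeper in the stay, admissibility is too coarse to see this constraint, and we need a separate argument.

\begin{lem}\label{l:deep}
Let $Q=[t,t+\sigma]$ lie in the initial segment of a forced stay $[a,b]$, with $t-a>N/50$.
\begin{enumerate}
\item[(a)] If $\#_\sigma Y_1\leq\delta e^{2\sigma}$ for all backward leaf sets $Y_1$ of $Q^-$, then $\|A_\cW\|\leq Ch^{-\epsilon}\delta^{1/2}$.
\item[(b)] If $Q^-$ lies in the terminal segment of a forced stay $[a',b']$, then $\|A_\cW\|\leq Ch^{-\epsilon}e^{-\sigma/2}$.
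\end{enumerate}
\end{lem}

\begin{proof}
Let the cut $t_*$ be the first time $t_k$ after $a+C$ in case (a), and after $\max(a,b')+C$ in case (b), where $C$ is large. Put
$$\kappa=e^{-2(t-t_*)},\quad\tau=e^{-(t_*-a)},\quad\eta=\kappa\tau e^{-2\sigma},\quad r_Y=h/\kappa,\quad\varrho=h/\eta.$$
Since segments have length at most $0.45N$, we have
\begin{equation}\label{e:sizes}
\kappa\leq h^{1/30},\qquad\eta\geq h^{0.91},\qquad\varrho\leq h^{0.09}\tau,\qquad\varrho\tau=r_Ye^{2\sigma}.
\end{equation}
Let $\pi$ be the projection of the stay $[a,b]$; it is determined by $O$. On $X$ we have $|\pi x|\leq C\eta$, because $b\geq2(t+\sigma)-a$. Enlarge $Y$ to its $r_Y$-neighborhood. There $|\pi y|\asymp\tau$.

By \eqref{e:localize} we may replace $1_X$ by a smooth cutoff $\psi$ to the box $\{|x-x_0|\leq C\kappa,\ |\pi x|\leq C\eta\}$, where $\pi x_0=0$. We apply Schur's test to the kernel $K(y,\tilde y)$ of $1_YB_\lambda^*\psi^2B_\lambda1_Y$.

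\emph{The kernel.} Fix $y\in Y$, normalized by $\la x_0,y\ra=-1$. Write $y=y_*+\pi y+\frac12|\pi y|^2x_0$, so that $y_*\in\ker\pi$ is null. Use the coordinates \eqref{e:phase} around $(x_0,y_*)$. Split those of $x$ into the normal part $\pi z$ and the tangential part $((1-\pi)z,s)$. Split those of $\tilde y$ likewise into $\pi y+v$ and a tangential part $\zeta$. The point $y$ corresponds to $v=0$, $\zeta=0$.

The phase of $K$ is $\Psi(x)=\Phi(x,\tilde y)-\Phi(x,y)$. Integrating by parts at scale $\eta$, we see that $K$ is negligible unless $|\tilde y-y|\leq h^{-\epsilon}\varrho$. In this region, \eqref{e:phase} shows that $v$ enters $\Psi$ only through
$$\la\pi z,v\ra=O(h^{1-\epsilon})\qquad\text{and}\qquad|\pi y+v|^2-|\pi y|^2=O(h^{-\epsilon}r_Ye^{2\sigma}).$$
At $x_0$ the tangential gradient of $\Psi$ has length $|\zeta|$. Over the box it changes by $O(\kappa|\zeta|+\kappa h^{-\epsilon}r_Ye^{2\sigma}+h^{1-\epsilon})$, which is $o(|\zeta|+r_Y)$. If $|\zeta|\geq r_Y$, the higher tangential derivatives are $O(|\zeta|/\kappa)$. Integrating by parts at scale $\kappa$, we find that $K$ is negligible outside
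$$D=\{|v|\leq Ch^{-\epsilon}\varrho,\ |\zeta|\leq h^{-\epsilon}r_Y\}.$$
The volume of the box gives $|K|\leq Ch^{-C\epsilon}/|D|$. So it suffices to bound the proportion of $v$ for which the point
\begin{equation}\label{e:disc}
y(v)=y+v+\big(\Re\la v,\pi y\ra+\tfrac12|v|^2\big)x_0,
\end{equation}
which has $\zeta=0$, lies within $Ch^{-\epsilon}r_Y$ of $Y$.

In the coordinates around $(x_0,y)$, the point $y(v)$ has fast coordinate $-\Im\la v,\pi y\ra$ and slow coordinate $v+\la v,y\ra x_0$, of length $|v|$. During $Q^-$ the slow coordinate has grown to at most
$$Ch^{-\epsilon}\varrho\,e^{t_*-t+N/2}=Ch^{-\epsilon}e^{t-a-N/2+2\sigma}\leq h^{0.049}.$$
Replacing $x_0$ by another forward endpoint from $O$ changes the orbit during $Q^-$ by at most the same amount, up to a small time shift. Thus during $Q^-$ all relevant orbits lie within $Ch^{0.049}$ of one fast stable leaf.

\emph{Case (a).} By the last remark, in each interval of length $r_Ye^{2\sigma}$ the relevant values of $\Im\la v,\pi y\ra$ lie in $C\delta e^{2\sigma}$ intervals of length $Ch^{-\epsilon}r_Y$. By \eqref{e:sizes}, this linear function of $v$ ranges over an interval longer than $r_Ye^{2\sigma}$. So the proportion is at most $Ch^{-\epsilon}\delta$.

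\emph{Case (b).} At the right endpoint of $Q^-$, the relevant orbits are within distance $C\epsilon N$ of each other. So at most $h^{-C\epsilon}$ projections $\pi'$ occur for the stay $[a',b']$. Since $t_*\geq b'+C$, each of them satisfies $|\pi'x_0|\asymp e^{t_*-b'}$, and $|\pi'v'|\leq C|\pi'x_0|$ for bounded $v'$. Since $Q^-$ lies in the second half of $[a',b']$, the relevant $v$ satisfy
$$|\pi'y(v)|\leq Ch^{-\epsilon}r_Y|\pi'x_0|.$$
By \eqref{e:disc}, $\pi'y(v)$ is a quadratic polynomial in $v,\bar v$ with antilinear term $\frac12\la\pi y,v\ra\pi'x_0$. The complex linear term $\pi'v$ cannot cancel it. So the supremum of the polynomial over $|v|\leq\varrho$ is at least $cr_Ye^{2\sigma}|\pi'x_0|$. By the Remez inequality the proportion is at most $Ch^{-C\epsilon}e^{-\sigma}$.
\end{proof}

The estimates \eqref{e:shallow} and Lemmas \ref{l:count} and \ref{l:deep} also hold with time reversed.

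\subsection{Long stays are rare}

An integer $t\in[-10,w+10]$ is a \emph{visit} of a center if its orbit meets $\cU'$ during $[t,t+1]$. The center is \emph{uncontrolled} if it has at most $\ve_2w$ visits, where $\ve_2>0$ will be fixed last. A word is uncontrolled if all its centers are.

Fix $\ve_1>0$ sufficiently small in terms of $P$ and $n$. For a large $L_0$ put
$$L_k=(100/\ve_1)^kL_0,\qquad\mu_k=(L_0/L_k)^3.$$
For a center, let $\lambda_k$ be the integer part of the measure of the set of $t\in[0,w]$ lying in a stay of length $\geq L_k$. If $\lambda_k$ is constant on each set of centers of a word, let $\lambda_k(I)$ be the sum of these constants over the blocks in $I$.

\begin{prop}\label{p:tail}
There is $L_0$ such that for each $k_*$ the following holds, provided $\ve_2$ is small enough. Let $\cW=\cW(h)$ be uncontrolled words on whose sets of centers $\lambda_0,\dots,\lambda_{k_*}$ are constant, and suppose that $\|A_\cW\|\geq h^{o(1)}$. Then for small $h$ and $k\leq k_*$,
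$$\lambda_k(I)\leq\mu_kN$$
for each interval $I$ of length $N$ which is a union of blocks and has distance at least $20kN/\ve_1$ from the ends of $[0,T_0N]$.
\end{prop}

\begin{proof}
The case $k=0$ is trivial. Assume the statement for $k$, and suppose that it fails for $k+1$ on $I$. Put $I'=I+[-10N/\ve_1,10N/\ve_1]$. The constants in the exponents below do not depend on $k$, $L_0$, $T_0$ or $\ve_2$.

\emph{Step 1: refinement.} On the blocks meeting $I'$, refine $\cW$ according to the following data of a center in the time interval $[-10,w+10]$:
\begin{itemize}
\item its visits;
\item its stays of length $\geq L_k$, with their indices $i$ and rounded endpoints;
\item the types of the exits from these stays, where for a stay of length $\ell$ we take $L=\lfloor\min(\ell,N/1000)\rfloor$.
\end{itemize}
By the inductive hypothesis there are at most $C\mu_kN/L_k+C$ such stays. Also $\mu_k\geq L_k^{-3}$. Counting the possible positions, we obtain for small $\ve_2$ a word $\cW'$ with
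\begin{equation}\label{e:lower}
\|A_{\cW'}\|\geq\exp\Big(-C\mu_k\frac{\log L_k}{L_k}N\Big).
\end{equation}

By Lemma \ref{l:cut} some orbit follows $\cW'$ on all blocks. Fix one. From now on a stay means a stay of this orbit of length at least $2L_k$. Within $I'$ such stays are forced by $\cW'$. Conversely, a stay of length $\geq3L_k$ of any orbit following $\cW'$ agrees with one of them up to bounded errors.

If $L_0$ is large, \eqref{e:lower} and Lemma \ref{l:verylong} show that no stay covers a subinterval of $I'$ of length $1.05N$. We give each exit the type recorded by $\cW'$. For a stay of length $\ell$, its parameter $r$ satisfies $r\geq c_0\ell$, where $c_0$ depends only on $P$ and $n$.

\emph{Step 2: obstructions.} We use the following terms for a time interval.
\begin{itemize}
\item It is \emph{forward thin} if it lies in an initial segment.
\item It is \emph{backward thin} if it lies in a terminal segment, or in $[b,b+r/5]$ for an isolated exit at time $b$.
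\item It is \emph{crowded} if it equals $[b-Pr/20,b-Pr/40]$ for a crowded exit at time $b$.
\item It is \emph{free} if no stay contains its middle third.
\end{itemize}
An interval $Q$ with $8L_k\leq|Q|\leq w/10$ is an \emph{obstruction} in either of two cases:
\begin{itemize}
\item $Q$ is forward thin, and $Q^-$ is backward thin or free;
\item $Q$ is free or crowded, and $Q^-$ is backward thin.
\end{itemize}
Call a free interval \emph{spoiled} if the $20$-neighborhood of the recorded visits is too large to serve as $\mathcal V$ in Lemma \ref{l:count}. Any disjoint family of spoiled intervals has total length at most $C\ve_2N$. An obstruction is spoiled if it involves a spoiled interval.

For an interval of length $\sigma$, the corresponding leaf sets have $\#_\sigma$ at most
\begin{itemize}
\item $Ce^{(2-c)\sigma}$ if it is free and unspoiled, by Lemma \ref{l:count};
\item $Ce^\sigma$ if it is crowded, by Lemma \ref{l:exit}(b);
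\item $C$ if it is thin, by \eqref{e:shallow} and Lemma \ref{l:exit}(a), unless it lies in a segment at distance more than $N/50$ from the end of the stay.
\end{itemize}
In the excepted case we use Lemma \ref{l:deep}, and otherwise Lemma \ref{l:leaf} and \eqref{e:volume}. Thus an unspoiled obstruction gives $\|A_{\cW'}\|\leq Ch^{-\epsilon}e^{-c|Q|}$. For large $L_0$ and small $\ve_2$, comparison with \eqref{e:lower} shows that
\begin{equation}\label{e:nomacro}
\text{there is no obstruction of length at least }\ve_1N/1000.
\end{equation}

\emph{Step 3: matching.} Let $[t_1,t_2]$ be forward thin, and let $50L_k\leq\sigma\leq\min(w,t_2-t_1)/10$. We claim that either $[t_1,t_2]$ contains an obstruction of length at least $\sigma/6$, or there is a stay $[a',b']$, with segments of length $A'$, such that
\begin{equation}\label{e:match}
a'\leq t_1-N/2+\sigma,\qquad b'-A'\geq t_2-N/2-\sigma.
\end{equation}
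Indeed, if $[t_1,t_1+\sigma]$ is not an obstruction, some stay contains the middle third of its partner. This stay has $A'\geq\sigma/6$. If the second inequality failed, its terminal segment would meet $[t_1,t_2]-N/2$ in an interval of length at least $\sigma/6$, giving an obstruction. The analogous statement holds for backward thin intervals with time reversed.

We deduce that all stays at distance at least $4N$ from the ends of $I'$ are shorter than $0.9N$. Suppose that $[a,b]$ is not, and apply \eqref{e:match} to its initial segment with $\sigma=\ve_1N$, using \eqref{e:nomacro}. We get a stay with
$$A'\geq0.45N-2\sigma,\qquad a'\leq a-N/2+\sigma,\qquad b'\geq a+0.39N.$$
Its length is at most $1.05N$, so $a'\geq a-0.66N$. Repeating the argument gives a stay with $A''\geq0.44N$, $a''\leq a-0.99N$ and $b''\geq a'+0.39N$. Thus $a-0.27N\leq b''\leq a+0.06N$. Its terminal segment contains $[a-0.38N,a-0.27N]$, which is the partner of a part of the initial segment of $[a,b]$. This contradicts \eqref{e:nomacro}. So from now on the segments of a stay are its two halves.

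\emph{Step 4: every long stay produces an obstruction.} Let $S$ be a stay meeting $I$ with $|S|\geq L_{k+1}/2$. For $j\in\{-1,0,1\}$, let \emph{row $j$} be the family of all stays translated by $-jN/2$. Among the members $S'$ of the three rows with $\dist(S',S)\leq2|S'|/\ve_1$ and $|S'|\leq N$, choose a longest one, $S^*$. Put $\ell=|S^*|\geq|S|$ and $\sigma=\ve_1\ell$. By maximality,
\begin{equation}\label{e:maximal}
\text{every member of the three rows which meets $S^*$ has length at most $\ell+\sigma$.}
\end{equation}
We claim that there is an obstruction of length at least $\sigma/6$ within distance $\ell$ of $S^*$ or of $S^*+N/2$.

Suppose not. By Step 3, the first half of a member of row $j$ near $S^*$ is contained, up to errors $\sigma$, in the first half of a member of row $j-1$. Likewise its second half is contained in the second half of a member of row $j+1$. Starting from $S^*$ and using \eqref{e:maximal}, we find members $S_{-1},S_0,S_1$ of the three rows whose endpoints are within $100\sigma$ of those of $S^*$. Let $m$ be the midpoint of $S_0$ and $b$ its exit time. By the choice of $\ve_1$, the parameter of this exit satisfies $r\geq10^4\sigma$.

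If the exit is crowded, its crowded interval lies in the second half of $S_{-1}$ and is an obstruction.

If it is isolated, then $[b,b+r/5]$ is backward thin. So row $1$ has a member $[a',b']$ with $b'\geq b+r/5-\sigma$ and midpoint $m'\leq b+\sigma$. If $m'>m+\sigma$, its first half meets $[m,b]$ in an interval of length at least $\sigma$, which gives an obstruction. If $m'\leq m+\sigma$, its length is at least $|S_0|+2r/5-4\sigma$, contradicting \eqref{e:maximal}. This proves the claim.

\emph{Step 5: conclusion.} By \eqref{e:nomacro}, $\ell<N/100$ in Step 4. Hence the obstructions found there involve only stays shorter than $N/50$, and the covering bounds of Step 2 apply to them.

Since $\lambda_{k+1}(I)>\mu_{k+1}N$, the stays $S$ cover a set of measure at least $c\mu_kN$. For each of them, $S$ or $S+N/2$ lies in a bounded dilate of its obstruction. By Vitali's covering lemma there are disjoint obstructions of total length at least $c\mu_kN$. For small $\ve_2$ we may discard the spoiled ones. We may also assume that the remaining ones lie in one interval of length $w$.

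Each has length at least $8L_0$, so for large $L_0$ its gain in \eqref{e:volume} absorbs the constants in \eqref{e:submult}. Lemma \ref{l:leaf} gives $\|A_{\cW'}\|\leq Ch^{-\epsilon}e^{-c\mu_kN}$. For large $L_0$ this contradicts \eqref{e:lower}.
\end{proof}

\subsection{The uncontrolled part}

\begin{prop}\label{p:uncontrolled}
There are $T_0$ and $\ve_2$ such that the word $\cW_0$ which assigns all uncontrolled centers to every block satisfies $\|A_{\cW_0}\|\to0$ as $h\to0$.
\end{prop}

\begin{proof}
With $L_0$ fixed, we will choose constants in the order $C_1$, $K$, $k_*$, $T_0$, $\ve_2$. Suppose that the norm is bounded below along a sequence $h\to0$. Refining at cost $N^{O(1)}$, we obtain words $\cW$ to which Proposition \ref{p:tail} applies. Take $T_0$ so large that its conclusion holds near a block $Q$ in the middle of $[0,T_0N]$ and near $Q^-$.

For an orbit, let $\ell(t)$ be the length of the longest stay containing $t$, or $0$ if there is none. Divide $Q$ and $Q^-$ in the same way into intervals of integer length $K$ and a remainder. Call such an interval $[t,t+K]$ \emph{regular} for the orbit if the orbit avoids $\cU$ on it and
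$$\sum_{j=0}^K\ell(t+j)^2\leq C_1K.$$

For an admissible orbit, at least $90\%$ of these intervals are regular. Indeed, by Proposition \ref{p:tail} the stays shorter than $2L_{k_*}$ contribute at most $CN(L_0^2+\sum_kL_{k+1}^2\mu_k)$ to the total sum. This is bounded independently of $k_*$, and we choose $C_1$ accordingly. The proportion of intervals meeting a longer stay is small if $k_*$ is large in terms of $K$. The proportion on which the orbit meets $\cU$ is $O(K\ve_2)$.

Consider the parts of a forward leaf set of $[t,t+K]$ and of a backward leaf set of its partner on which these intervals are regular. Let $X$ be the $e^{-2K}$-neighborhood of the first. Let $Y$ be the $e^{-2K}$-neighborhood of the second, dilated by $\vartheta e^{2K}$. We check the hypotheses of Lemma \ref{l:bd} for any given $\delta$, with $\nu$ and $B$ independent of $K$.

For a point of $X$, $\ell(t+k)$ is bounded in terms of $C_1$ and $\delta$ for all but $\delta^2K/2$ values of $k$. By Lemma \ref{l:holes} the point is $\nu$-good at these scales, except for boundedly many near $0$ and $K$.

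For a point of $Y$, apply Lemma \ref{l:count} backwards from the time $t-N/2+k+j$ with $\sigma=\frac12\log j$. For $k+j\leq K$ this gives
$$n_j\leq Cj^{1-c}+Cj\,1_{\{\ell(t-N/2+k+j)\geq\frac14\log j\}}.$$
For $k+j>K$ we have $n_j\leq C+Cje^{-2(k+j-K)}$. So the average over $k$ of $\sum n_j/j^2$ is at most $C+CC_1\sum_{j\geq2}(j\log^2j)^{-1}$, and Markov's inequality provides $B$.

Thus for large $K$ the regular parts satisfy $\cN_K\leq C\delta$. Split the leaf sets of $Q$ and $Q^-$ according to which intervals are regular. There are at most $4^{w/K}$ pairs of pieces. For each pair, at least half of the intervals are regular on both sides. By Lemma \ref{l:leaf} and \eqref{e:submult},
$$\|A_\cW\|\leq C_\epsilon h^{-\epsilon}\big(C\delta^{1/2}\big)^{w/K}.$$
For small $\delta$ this is $O(h^c)$, a contradiction.
\end{proof}

\subsection{Semiclassical control}

We now prove Theorem \ref{t:semi}. Let $\Theta$ and $\Theta'$ be the sums of $\Op_h(\theta_\omega)$ over the uncontrolled centers and over the remaining centers. Put
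$$\mathcal R=\|\Op_h(q)u\|+\frac Nh\|(-h^2\Delta-1)u\|.$$
By the spectral theorem, $\|U(t)u-e^{-it/(2h)}u\|\leq\mathcal R$ for $|t|\leq N$.

On the support of the symbol of $\Theta'$, the average of $|q|^2\circ\varphi_t$ over $t\in[-20,w+20]$ is at least $c\ve_2$. These times are far below the Ehrenfest time. Egorov's theorem and the sharp G\aa rding inequality in $S_{1/36}$ therefore give
$$\|\Theta'u\|^2\leq\frac Cw\int_{-20}^{w+20}\|\Op_h(q)U(t)u\|^2dt+o(1)\|u\|^2\leq C\mathcal R^2+o(1)\|u\|^2.$$
The elliptic estimate bounds $(1-\Theta-\Theta')u$ in the same way, so $\|u-\Theta u\|\leq C\mathcal R+o(1)\|u\|$. The operator $A_{\cW_0}$ is a product of a fixed number of factors $\Theta$ and $U(w)$. Removing them one at a time, we get
$$\|u\|\leq\|A_{\cW_0}u\|+C\mathcal R+o(1)\|u\|.$$
Proposition \ref{p:uncontrolled} now gives \eqref{e:semi}. \qed

\subsection{From semiclassical control to observability and control}

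The remaining steps are known. Take $q$ supported over $\Omega$. By the argument of Burq--Zworski \cite[Theorems 4 and 7]{bz}, \eqref{e:semi} implies that for every $T>0$
$$\|u_0\|^2_{L^2(M)}\leq C\int_0^T\|e^{it\Delta}u_0\|^2_{L^2(\Omega)}dt+C\|u_0\|^2_{H^{-4}(M)}.$$
The last term is removed by compactness and unique continuation for eigenfunctions, which proves Theorem \ref{t:observe}. Theorem \ref{t:control} is the dual statement \cite{lions}. All these steps are written out in \cite[\S2]{jin}. They use only \eqref{e:semi} and the fact that $M$ is compact and connected. \qed

\end{document}
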